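\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[BLOCH VARIETIES OF GENERIC ELLIPTIC OPERATORS]{IRREDUCIBILITY OF BLOCH VARIETIES FOR GENERIC PERIODIC ELLIPTIC OPERATORS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Bloch variety of a periodic operator $-\Delta_g+V$ is irreducible for a generic metric of class $C^\beta$, $\beta<2$, and a generic smooth potential. This holds in every dimension $n\ge2$, on $\R^n$ and on every other free abelian covering of a closed manifold. If a smooth metric has a stable closed geodesic that does not close up in the covering, then the metric can be kept fixed and only the smooth potential needs to be generic.

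The proof has two steps. We first show that a component containing a nonconstant band contains a band in every sufficiently high and wide energy window. We then use a Gaussian beam, which sweeps across the window as the quasimomentum varies, to join all these bands.
\end{abstract}
\maketitle

\section{Introduction}

The Bloch variety of a periodic operator records which energies are compatible with which complex quasimomenta. When it is irreducible, any open piece of one band function determines all the bands by analytic continuation. Irreducibility is a long-standing question of Floquet theory; see \cite[Conjecture 5.17]{Kuc16}. For $-\Delta+V$ on $\R^n$ it was proved by Kn\"orrer and Trubowitz \cite{KT90} when $n=2$, and recently by Liu \cite{Liu26} for every $n$ and every continuous $V$. The discrete Schr\"odinger operator on $\Z^d$ was treated in \cite{Liu22}.

For general periodic graphs one must allow exceptions. Faust and Liu \cite{FL26} proved irreducibility for generic edge weights and potentials. Li \cite{Li26} then fixed the weights, varied only the potential, and showed that the Bloch variety is generically irreducible unless the quotient graph is disconnected or the operator is a Cartesian product.

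This paper studies the corresponding problem for differential operators, where a periodic metric takes the place of the edge weights. The earlier methods do not apply. The proofs on $\R^n$ compare the operator with the flat Laplacian at large imaginary quasimomenta. The proofs on graphs rest on a Zariski dichotomy, which is not available for transcendental varieties. For a variable principal part in dimension $n\geq3$, even the absence of flat bands is a separate conjecture \cite[Conjecture 6.13]{Kuc16}, recently proved for generic coefficients in \cite{Ten26}. To our knowledge, no irreducibility theorem was known for general variable principal parts in these dimensions.

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $X\to M$ be a connected normal covering with group $\Z^d$, $d\ge1$. The main example is $\R^n\to\R^n/\Z^n$. A metric $g$ and a real potential $V$ on $M$ define an operator $H=-\Delta_g+V$ on $X$. Its Bloch variety $\mathcal B_{g,V}$ is the set of $(z,\lambda)\in(\C^*)^d\times\C$ for which
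\[
Hu=\lambda u,\qquad u(x+\gamma)=z^\gamma u(x)\quad(\gamma\in\Z^d)
\]
has a nonzero solution. Every smooth real periodic elliptic operator $-\rho^{-1}\operatorname{div}(A\nabla)+V$ takes this form after conjugation by a periodic function.

Let $\mathcal G^\beta$ be the space of metrics that are $C^\beta$ limits of smooth metrics. A property is \emph{generic} if it holds on a residual set.

\begin{thm}\label{main1}
Let $0\le\beta<2$. For generic $(g,V)\in\mathcal G^\beta\times C^\infty(M;\R)$, the Bloch variety $\mathcal B_{g,V}$ is irreducible.
\end{thm}

We deduce this from a theorem in which, as in \cite{Li26}, only the potential varies. Call a closed geodesic in $M$ \emph{stable} if it is embedded, its class $\gamma\in\Z^d$ is nonzero, and its linear Poincar\'e map has eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_{n-1}}$, where $\theta\in\R^{n-1}$ satisfies
\begin{equation}\label{dioph}
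\dist(a\cdot\theta,2\pi\Z)\ge c|a|^{-\tau}\qquad(a\in\Z^{n-1}\setminus\{0\})
\end{equation}
for some $c,\tau>0$. Almost every $\theta$ satisfies \eqref{dioph}.

\begin{thm}\label{main2}
If the smooth metric $g$ has a stable closed geodesic, then $\mathcal B_{g,V}$ is irreducible for generic $V\in C^\infty(M;\R)$.
\end{thm}

\begin{cor}\label{smooth}
There is a $C^\infty$-open set $\mathcal U$ of smooth metrics, dense in $\mathcal G^\beta$ for every $\beta<2$, such that $\mathcal B_{g,V}$ is irreducible for $C^\infty$-generic $(g,V)\in\mathcal U\times C^\infty(M;\R)$.
\end{cor}

Genericity cannot be dropped from Theorem \ref{main1}, because some abelian coverings carry flat bands \cite{KOS89}. Our results do not settle the $C^\infty$ problem for every metric. For example, Theorem \ref{main2} says nothing about a fixed negatively curved metric. We also make no claim about Fermi varieties.

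Here is an outline of the proof. We restrict the Bloch variety to a complex line of quasimomenta. For generic $V$ the resulting curve is smooth, so it suffices to show that it is connected.

The first step is a reduction to high energy. We show that a component containing a nonconstant band also contains a band in $[\Lambda,\Lambda^{10n}]$ for every large $\Lambda$. This holds uniformly under small changes of $V$. It therefore suffices to find one small perturbation that joins all the bands in one such window.

The second step produces this perturbation. A Gaussian beam along the stable geodesic gives an approximate eigenvalue that moves through the whole window as the quasimomentum varies. It forces any two consecutive bands to come extremely close somewhere. If they lay in different components, a local resultant would have no zeros, and Harnack's inequality would keep it extremely small on a whole disc. A small random potential supported away from the beam rules this out for all pairs of bands at once.

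Several tools are borrowed. The use of Ueda's lemma together with positivity comes from \cite{Liu26}. Gaussian beams are classical \cite{BB91,Ral76}. The estimate on eigenvalue clusters adapts the proof by Combes, Germinet and Klein \cite{CGK09} of Minami's estimate \cite{Min96}.

Section \ref{basic} fixes the setting, and Section \ref{simple} proves some simple generic properties. Section \ref{reduction} contains the reduction to high energy. Sections \ref{beams} and \ref{clusters} study beams and clusters. Section \ref{high} treats high energies and proves the main results.

\section{Basic setting}\label{basic}

\subsection{Floquet operators}
Choose a smooth $\mathbf h:X\to\R^d$ with $\mathbf h(x+\gamma)=\mathbf h(x)+\gamma$. The operator $H(k)=e^{-ik\cdot\mathbf h}He^{ik\cdot\mathbf h}$, $k\in\C^d$, acts on $L^2(M)$ and has compact resolvent. The Bloch variety is the set of $(e^{ik},\lambda)$ such that $\lambda$ is an eigenvalue of $H(k)$. Locally it is the zero set of
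\[
F(k,\lambda)=\det(\lambda-A(k)),
\]
where the holomorphic matrix $A(k)$ represents $H(k)$ on the range of a Riesz projection \cite[Chapter VII]{Kat95}. Eigenvalues and components are counted with the multiplicities given by $F$.

For a continuous metric we define $H(k)$ by its form. The eigenvalue problem is then that of a compact operator on $H^1(M)$ which depends continuously on $(g,V)$ in the uniform norm. Hence $F$ also depends continuously on $(g,V)$.

We use Ueda's lemma in the form stated in \cite[Section 3.2]{Liu26}. Let $G\subset\C^d$ be open. Let $Y$ be an effective divisor in $G\times\C$ whose fibres $Y_k$ are discrete and avoid a fixed number $\lambda_*$. If $p\ge1$ is an integer and the tails of $\sum_{\lambda\in Y_k}|\lambda-\lambda_*|^{-p}$ tend to zero locally uniformly in $k$, then $\sum_{\lambda\in Y_k}(\lambda-\lambda_*)^{-p}$ is holomorphic on $G$.

\begin{lem}\label{ueda}
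Let $R\ge1$ and $\zeta=CR^2$, where $C$ is large in terms of $g$ and $\|V\|_\infty$. For $|k|<R$, every eigenvalue $\lambda$ of $H(k)$ satisfies
\[
\lambda+\zeta\ne0,\qquad |\arg(\lambda+\zeta)|\le\pi/(12n).
\]
If $Y$ is a union of irreducible components, $\zeta'\ge\zeta$ and $p\ge n$, then $\sum_{\lambda\in Y_k}(\lambda+\zeta')^{-p}$ is holomorphic for $|k|<R$. Every irreducible component contains a point with $k=0$.
\end{lem}

\begin{proof}
For $\|u\|=1$ we have
\[
\re\langle H(k)u,u\rangle\ge\tfrac12\|\nabla u\|^2-C'R^2,\qquad
|\im\langle H(k)u,u\rangle|\le C'R\|\nabla u\|+C'R^2.
\]
This gives the first assertion. It also shows that $(H(k)+\zeta')^{-1}:H^{-1}\to H^1$ is bounded uniformly for $|k|<R$. By Weyl's inequality between eigenvalues and singular values, $\sum|\lambda+\zeta'|^{-3n/4}$ is uniformly bounded, so Ueda's lemma applies.

The function $\re\sum_{\lambda\in Y_k}(\lambda+\zeta)^{-n}$ is harmonic and nonnegative, and it vanishes exactly where $Y_k$ is empty. For large $R$ it is positive somewhere, and hence everywhere.
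\end{proof}

\subsection{The Bloch curve}
Fix a nonzero $\ell\in\Z^d$ and a smooth real function $h$ on $X$ with $h(x+\gamma)=h(x)+\ell\cdot\gamma$. Put $H_t=e^{-ith}He^{ith}$, which is similar to $H(t\ell)$, and $\dot H_t=\partial_tH_t$. The \emph{Bloch curve} is
\[
\mathcal C=\{(t,\lambda)\in(\C/2\pi\Z)\times\C:\ \lambda\text{ is an eigenvalue of }H_t\}.
\]
Lemma \ref{ueda} holds for $\mathcal C$ with the same proof. We call $\mathcal C$ \emph{smooth} if the differential of $F(t\ell,\lambda)$ is nonzero at every point of $\mathcal C$.

\begin{lem}\label{curve}
If $\mathcal C$ is smooth and connected, then $\mathcal B_{g,V}$ is irreducible.
\end{lem}

\begin{proof}
Each point of $\mathcal C$ maps to a smooth point of $\mathcal B_{g,V}$, which lies on exactly one irreducible component. This component is locally constant along $\mathcal C$, hence constant. By Lemma \ref{ueda}, every component contains the image of a point of $\mathcal C$.
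\end{proof}

For real $t$, let $\lambda_1(t)\le\lambda_2(t)\le\cdots$ be the eigenvalues of $H_t$. The graph of $\lambda_j$ is called \emph{band} $j$. It is connected, so it lies in one connected component of $\mathcal C$. We shall use Weyl's law and the Lipschitz bound
\begin{equation}\label{lip}
|\lambda_j'(t)|\le C(1+|\lambda_j(t)|)^{1/2}.
\end{equation}
Both hold uniformly for bounded $\|V\|_\infty$.

Let $\mathcal O_j$ be the set of $(g,V)$ for which $(0,\lambda_1(0))$ and $(0,\lambda_j(0))$ are joined by a path in $\mathcal C$ consisting of algebraically simple eigenvalues. This set is open in the uniform topology. So is the set of $(g,V)$ for which $\mathcal C$ is smooth on a given compact set. Therefore
\begin{equation}\label{good}
\mathcal I_\ell=\{(g,V):\mathcal C\text{ is smooth}\}\cap\bigcap_j\mathcal O_j
\end{equation}
is a $G_\delta$ set. By Lemmas \ref{ueda} and \ref{curve}, $\mathcal B_{g,V}$ is irreducible for $(g,V)\in\mathcal I_\ell$. It remains to prove density statements for $\mathcal I_\ell$, and for these we may take $g$ smooth.

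Throughout, $D=-i\partial$, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm.

\section{Simple generic properties}\label{simple}

The first two lemmas hold for every smooth metric.

\begin{lem}\label{bertini}
For generic $V\in C^\infty(M;\R)$, the curve $\mathcal C$ is smooth.
\end{lem}

\begin{proof}
It suffices to prove density of smoothness on a fixed compact set $\mathcal K$. Suppose that $\ker(H_t-\lambda)$ has dimension $r\ge1$. Choose a basis $\psi_a$ of it, and a basis $\widetilde\psi_b$ of the kernel of the transpose $H_{-t}-\lambda$.

The Lyapunov--Schmidt reduction for $V+W$ gives a holomorphic $r\times r$ matrix $\mathcal M(t,\lambda,W)$ that vanishes at the given point. Its kernel has the same dimension as that of the operator, and $\det\mathcal M$ equals $F$ up to a unit. Its derivative in $W$ is the matrix $(\int W\psi_a\widetilde\psi_b)$.

By strong unique continuation \cite{Aro57}, taking Taylor series at a point is injective on both kernels. Compare leading monomials. This shows that, for subspaces of dimension $r'$ of the two kernels, the products span a space of dimension at least $2r'-1$. Thus the derivative in $W$ has rank $1$ if $r=1$, and rank at least $3$ if $r\ge2$.

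There is a finite-dimensional real space $\mathcal W$ of smooth potentials such that these rank bounds hold, using only directions in $\mathcal W_\C$, at all points near $\mathcal K\times\{0\}$ in $\C^2\times\mathcal W_\C$. Otherwise, take increasing spaces with dense union, and a sequence of bad points approaching $\mathcal K\times\{0\}$. Subspaces of dimension $1$ or $2$ of their kernels subconverge to subspaces of the limiting kernels. This contradicts the previous paragraph and the lower semicontinuity of rank.

The points with $r\ge2$ now lie in countably many submanifolds of codimension $3$ in $\C^2\times\mathcal W_\C$. The points with $r=1$ form a manifold. On it, $d_{t,\lambda}F=0$ holds exactly at the critical points of the projection to $\mathcal W_\C$. So the bad parameters lie in countably many complex submanifolds of positive codimension in $\mathcal W_\C$. These meet $\mathcal W$ in a null set.
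\end{proof}

\begin{lem}\label{nonflat}
For generic $V\in C^\infty(M;\R)$, every $\lambda_j(0)$ is simple and satisfies $\lambda_j''(0)\ne0$.
\end{lem}

\begin{proof}
Generic simplicity is due to Albert \cite{Alb75}. Suppose that $\lambda_j(0)$ is simple and $\lambda_j''(0)=0$ for all $V$ in an open set. Choose normalized Bloch eigenfunctions $u_t$ on $X$, analytic in real $t$, with $u_{-t}=\overline{u_t}$. Then
\[
u_t=\psi_0+it\psi_1-\tfrac12t^2\psi_2+O(t^3),
\]
where the $\psi_i$ are real. Since $\lambda_j'(0)=\lambda_j''(0)=0$, all three solve $H\psi=\lambda_j(0)\psi$.

The derivative of $\lambda_j(t)$ in the direction $W$ is $\int_MW|u_t|^2$. The coefficient of $t^2$ in $|u_t|^2$ must therefore vanish, that is, $\psi_1^2=\psi_0\psi_2$. On a ball where $\psi_0\ne0$, both $w=\psi_1/\psi_0$ and $w^2=\psi_2/\psi_0$ solve $\operatorname{div}(\psi_0^2\nabla\,\cdot\,)=0$. Hence $\nabla w=0$ there. By unique continuation, $\psi_1$ is a multiple of $\psi_0$ on $X$. This contradicts the relation $\psi_1(x+\gamma)=\psi_1(x)+(\ell\cdot\gamma)\psi_0(x)$.
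\end{proof}

In particular, generic smooth potentials leave no flat band for any smooth metric. The graph version of this fact is the main result of \cite{FK25}.

Let $\mathcal U_\ell$ be the set of smooth metrics having an embedded closed geodesic whose class satisfies $\ell\cdot\gamma\ne0$ and whose Poincar\'e map has $2n-2$ distinct eigenvalues of modulus one. The next lemma uses a standard perturbation argument; compare \cite{KT72}.

\begin{lem}\label{geod}
The set $\mathcal U_\ell$ is $C^\infty$-open, and it is dense in $\mathcal G^\beta$ for $\beta<2$. Metrics with a stable closed geodesic satisfying $\ell\cdot\gamma\neq0$ are $C^\infty$-dense in $\mathcal U_\ell$.
\end{lem}

\begin{proof}
Openness holds because the geodesic is nondegenerate, and simple eigenvalues of a symplectic matrix cannot leave the unit circle.

In Fermi coordinates $(s,y)$ along an embedded closed geodesic, the linearized flow has Hamiltonian $\frac12(|p|^2+K(s)y\cdot y)$, where $K$ is the curvature matrix. Add to the metric the tensor
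\[
\chi(y)\bigl(-(B(s)y\cdot y)\,ds^2+2(A(s)y\cdot dy)\,ds\bigr),
\]
where $B$ is symmetric, $A$ is antisymmetric and $\chi$ is a cutoff. The curve remains a geodesic, and the Hamiltonian becomes $\frac12(|p-Ay|^2+(K+B)y\cdot y)$.

We claim that the map from $(A,B)$ to the Poincar\'e map is a submersion at $0$. An annihilator of the range of its derivative is a symmetric tensor $Z(s)$ on $(y,p)$-space, transported by the linearized flow, with $Z_{yy}=0$ and $Z_{yp}$ symmetric. Since $Z_{yy}'=Z_{yp}+Z_{yp}^T$, we get $Z_{yp}=0$. Since $Z_{yp}'=Z_{pp}-Z_{yy}K$, we get $Z_{pp}=0$. This proves the claim. Every nearby symplectic matrix is thus realized by a $C^\infty$-small perturbation, which gives the last assertion.

For any smooth metric, a shortest loop with $\ell\cdot\gamma\ne0$ is an embedded closed geodesic, since a self-intersection would split it into two shorter loops. Take $A=0$ and $B=I-K$, with the cutoff $\chi(y/\rho)$. This perturbation is $O(\rho^{2-\beta})$ in $C^\beta$. The new Poincar\'e map is both symplectic and orthogonal, so it is a limit of such matrices with distinct eigenvalues. A further small perturbation puts the metric in $\mathcal U_\ell$.
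\end{proof}

\section{Reduction theorem}\label{reduction}

\begin{thm}\label{window}
Fix a smooth metric and $c_0,C_0>0$. The following holds for all large $\Lambda$. Suppose that $\|V\|_\infty\le C_0$, $\lambda_j(0)\le C_0$ and $\max\lambda_j-\min\lambda_j\ge c_0$. Then the connected component $Y$ of $\mathcal C$ containing band $j$ contains a band $m$ with $\lambda_m(0)\in[\Lambda,\Lambda^{10n}]$.
\end{thm}

\begin{proof}
Suppose not. Put $R=\Lambda^n$ and $S=\Lambda^{3n}$. By Lemma \ref{ueda} and periodicity, we can choose $\zeta=CR^2$ so that $|\arg(\lambda+\zeta)|\le\pi/(12n)$ on the part of $\mathcal C$ where $|\im t|<2R$. Define
\[
f(\lambda)=\left(\frac{S(\lambda+\zeta)}{(\lambda+\zeta+S)^2}\right)^n,\qquad
\Phi(t)=\re\sum_{\lambda\in Y_t}f(\lambda).
\]
On this part of $\mathcal C$ we have $|\arg f|\le\pi/4$. Also, $f$ is a linear combination of the functions $(\lambda+\zeta+S)^{-p}$ with $n\le p\le2n$. So $\Phi$ is nonnegative, harmonic and $2\pi$-periodic on the strip $|\im t|<2R$.

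By Weyl's law, the eigenvalues below $\Lambda$ contribute at most $C\Lambda^{n/2}(\zeta/S)^n$ to $\Phi(0)$. Those above $\Lambda^{10n}$ contribute at most $CS^n\Lambda^{-5n^2}$. Hence $\Phi(0)\to0$ as $\Lambda\to\infty$. Harnack's inequality gives $\Phi(t)\le C\Phi(0)$ for $|\im t|\le R$.

If $|\lambda+\zeta|=S$, then $|f(\lambda)|\ge4^{-n}$. Thus $Y_t$ has no point on this circle when $|\im t|\le R$. The points of $Y_t$ inside the circle are therefore the roots of a monic polynomial $\Psi(t,\lambda)$, whose coefficients are holomorphic and periodic in $t$. Its degree $q$ satisfies $1\le q\le C\Lambda^{n/2}$. For real $t$, one of its roots is $\lambda_j(t)$.

For $|\lambda|\le2S$ and $|\im t|\le R$ we have $|\Psi(t,\lambda)|\le(4S)^q$. Estimating the Fourier coefficients in $t$ gives
\[
|\Psi(t,\lambda)-\Psi(0,\lambda)|\le C(4S)^qe^{-R}\le e^{-R/2}\qquad(t\in\R).
\]
Taking $\lambda=\lambda_j(t)$ shows that $\lambda_j(t)$ lies within $e^{-R/(2q)}$ of a root of $\Psi(0,\cdot)$. So the range of $\lambda_j$ has length at most $2qe^{-R/(2q)}$, which is less than $c_0$ for large $\Lambda$. This is a contradiction.
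\end{proof}

\section{Beams along a stable geodesic}\label{beams}

From now on $g$ is smooth and has a stable closed geodesic, of length $L$ and class $\gamma$. Choose $\ell$ so that $\nu=\ell\cdot\gamma\ne0$. Let $T_r$ be the tube of radius $r$ about the geodesic.

A fixed small tube has Fermi coordinates $(s,y)\in\R\times\R^{n-1}$, with the identification $(s,y)\sim(s+L,Oy)$ for an orthogonal matrix $O$. In these coordinates,
\[
g_{ab}=\delta_{ab}+O(|y|^2),\qquad g^{ss}=1+K(s)y\cdot y+O(|y|^3).
\]
Choose $h$ so that $dh=(\nu/L)\,ds$ in this tube. In this section we identify a function on $M$ with its product with $e^{ith}$, which satisfies $u(s+L,Oy)=e^{i\nu t}u(s,y)$.

Put $Y=\sqrt\kappa\,y$. Taylor expansion of the coefficients gives
\begin{equation}\label{expand}
(H-\kappa^2)\bigl(e^{i\kappa s}v(s,Y)\bigr)\sim
\kappa e^{i\kappa s}\Bigl(2\mathcal D+\sum_{j\ge1}\kappa^{-j/2}\mathcal L_j\Bigr)v,
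\end{equation}
where $\mathcal D=D_s+\frac12(|D_Y|^2+K(s)Y\cdot Y)$. The $\mathcal L_j$ are differential operators whose coefficients are polynomial in $Y$, and they are invariant under the identification.

The propagator of $\mathcal D$ is metaplectic, and its monodromy quantizes the Poincar\'e map. Transporting a suitable Hermite basis gives solutions $v_a$ of $\mathcal Dv_a=0$, indexed by $a\in\Z_{\ge0}^{n-1}$, with the following standard properties \cite{BB91,Ral76,Zel97}.
\begin{enumerate}
\item For each $s$, the $v_a(s,\cdot)$ form an orthonormal basis of $L^2(\R^{n-1})$. The function $v_0$ is a Gaussian, and the $v_a/v_0$ form a basis of the polynomials in $Y$.
\item For a real $\theta_0$ and a suitable choice of signs of the $\theta_j$,
\[
v_a(s+L,OY)=e^{-i(\theta_0+a\cdot\theta)}v_a(s,Y).
\]
\item Each norm $\|Y^\alpha D_Y^{\alpha'}D_s^jv_a\|$ grows at most polynomially in $|a|$, and
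\[
\sum_a|a|\,|\langle f,v_a\rangle|^2\le C\bigl(\|Yf\|^2+\|\nabla_Yf\|^2\bigr).
\]
\end{enumerate}

\begin{lem}\label{beam}
Let $V$ be smooth and $N\ge1$. Put $t(\kappa)=(\kappa L-\theta_0)/\nu$. For large $\kappa$ there are a continuous real function $\mu(\kappa)=\kappa^2+O(\kappa)$ and unit vectors $\varphi_\kappa$ such that
\[
\|(H_{t(\kappa)}-\mu(\kappa))\varphi_\kappa\|\le C\kappa^{-N},\qquad
\|\varphi_\kappa\|_{L^2(M\setminus T_r)}\le Ce^{-c\kappa r^2}.
\]
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of finite sums $\sum f_a(s)v_a$, where $f_a$ is smooth and $f_a(s+L)=e^{ia\cdot\theta}f_a(s)$. By (1) and (2), each $\mathcal L_j$ preserves $\mathcal P$. Since $\mathcal D(f_av_a)=(D_sf_a)v_a$, condition \eqref{dioph} gives $\mathcal P=\C v_0\oplus\mathcal D\mathcal P$.

We can therefore solve the eigenvalue equation in \eqref{expand} recursively in powers of $\kappa^{-1/2}$, starting from $v_0$. Truncate both series, cut off in the fixed tube, and normalize. By self-adjointness, the imaginary part of the approximate eigenvalue is bounded by the error, so we may discard it.
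\end{proof}

The next lemma shows that a thin tube holds at most two approximate eigenfunctions at a given energy, and that they travel in opposite directions.

\begin{lem}\label{guided}
There is $\e_0\in(0,1/10)$ with the following property. Fix $C_0$, let $\kappa$ be large, let $t$ be real, and put $r=\kappa^{-1/2+\e_0}$. Suppose that $\|V\|_\infty\le C_0$ and that every unit vector $u$ of a subspace $\mathcal E$ satisfies
\[
\|(H_t-\kappa^2)u\|\le C_0,\qquad\|u\|_{L^2(M\setminus T_r)}\le\kappa^{-1}.
\]
Then $\dim\mathcal E\le2$. If $\dim\mathcal E=2$, there are unit vectors $u_\pm\in\mathcal E$ with $\pm\langle\dot H_tu_\pm,u_\pm\rangle\ge1$.
\end{lem}

\begin{proof}
A Hermitian form on a three-dimensional space is semidefinite on some plane. So the first assertion follows from the second, and we assume that $\dim\mathcal E=2$.

\emph{Step 1: transverse localization.}
Let $u\in\mathcal E$ be a unit vector. Elliptic estimates give $\|u\|_{H^j}\le C\kappa^j$ for $j\le2$. Caccioppoli's inequality gives $\|\nabla u\|_{L^2(M\setminus T_{2r})}\le C$. Multiply $u$ by a cutoff supported in the fixed tube. This changes $\langle\dot H_tu,u\rangle$ by $O(1)$, and afterwards
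\[
\|(\Delta_g+\kappa^2)u\|\le C,\qquad\||y|u\|\le Cr,\qquad\||y|\nabla u\|\le C\kappa r.
\]
Write $G^{ab}=\sqrt{\det g}\,g^{ab}=\delta^{ab}+O(|y|^2)$. Pair the equation with $y\cdot\nabla_yu+\frac{n-1}2u$ and integrate by parts. This gives
\[
\|\nabla_yu\|^2\le C\bigl(\||y|\nabla u\|^2+\kappa^2\||y|u\|^2+\kappa r\bigr)\le C\kappa^2r^2.
\]
With $R=\kappa^{\e_0}$, we have shown that $\|Yu\|+\|\nabla_Yu\|\le CR$.

Put $A=R^3$ and
\[
E_a=\kappa^{(n-1)/4}e^{i\kappa s}v_a(s,\sqrt\kappa\,y),\qquad
u^+=\tfrac12(u+\kappa^{-1}D_su).
\]
Let $P(s)$ be the orthogonal projection in $L^2(dy)$ onto the span of the $E_a(s,\cdot)$ with $|a|\le A$. Below, $A^C$ denotes a power of $A$ whose exponent does not depend on $\e_0$. We choose $\e_0$ so small that each such power is $o(\kappa^{1/2})$.

By (3), $w=(1-P)u$ satisfies $\|w\|\le CR^{-1/2}$. The first two $s$-derivatives of $P$ are $O(A^C)$, so $\|D_s^2w\|\le C\kappa^2$. Hence $\|D_sw\|^2\le\|w\|\,\|D_s^2w\|=o(\kappa^2)$. It follows that
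\begin{equation}\label{tail}
\|(1-P)u^+\|=o(1).
\end{equation}

\emph{Step 2: at most one forward mode.}
For $|a|\le A$ define
\[
b_a(s)=\frac1{2i\kappa}\int G^{sb}\bigl(\overline{E_a}\,\partial_bu-u\,\partial_b\overline{E_a}\bigr)\,dy,
\]
where the coordinate index $b$ is summed. By \eqref{expand}, $(\Delta_g+\kappa^2)E_a=O(\kappa^{1/2}A^C)$ in $L^2$ of the tube. Green's identity gives the first of the following estimates in $L^2(0,L)$, and the definition of $b_a$ gives the second:
\begin{equation}\label{wronsk}
b_a'=O(\kappa^{-1/2}A^C),\qquad
b_a-\int u^+\overline{E_a}\,dy=O(\kappa^{-1/2}A^C).
\end{equation}
By (2), $b_a(s+L)=e^{i\phi_a}b_a(s)$, where $\phi_a=\nu t-\kappa L+\theta_0+a\cdot\theta$. Therefore
\[
|e^{i\phi_a}-1|\,\sup|b_a|=O(\kappa^{-1/2}A^C).
\]
By \eqref{dioph}, we have $|e^{i\phi_a}-1|\ge c'A^{-\tau}$ for all $|a|\le A$, with at most one exception $a_*$. This exception does not depend on $u$.

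Since $\dim\mathcal E=2$, we can choose $u$ with $b_{a_*}(0)=0$. Then $b_a=O(\kappa^{-1/2}A^C)$ for all $|a|\le A$. Summing over $a$ and using \eqref{wronsk} gives $\|Pu^+\|=o(1)$. Together with \eqref{tail}, this shows that $D_su=-\kappa u+o(\kappa)$. Hence
\[
\langle\dot H_tu,u\rangle=2\re\int\langle Du,dh\rangle_g\,\overline u=-\frac{2\nu}L\kappa+o(\kappa).
\]
The same argument for $\overline{\mathcal E}$ and $-t$ gives a vector with the opposite sign.
\end{proof}

\section{Splitting of clusters}\label{clusters}

Fix a smooth potential $V_0$ and put $\e=\e_0/4$. For large $E$, set
\[
I=[E/4,\,4E^{1+\e}],\qquad r=E^{-1/4+\e}.
\]
If $\kappa^2\in[E/8,8E^{1+\e}]$, then
\begin{equation}\label{scales}
2r\le\kappa^{-1/2+\e_0},\qquad 2/E\le1/\kappa,\qquad\kappa r^2\ge cE^{2\e}.
\end{equation}
Call a unit vector $u$ \emph{visible} if $\|u\|_{L^2(M\setminus T_{2r})}\ge1/E$.

\begin{lem}\label{random}
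There is an integer $C_1$ such that, for all integers $N\ge3$ and $B>C_1$, there is an integer $N_1$ with the following property. Let $E$ be large and put $\sigma=E^{-N_1}$. For every smooth $V$ with $\|V-V_0\|_\infty\le2$, there is a random smooth real potential $W$ that vanishes on $T_r$, satisfies $\|W\|_{C^N}\le E^{-N}$, and has these properties for each real $t$.
\begin{enumerate}
\item[(i)] For $m\ge3$, the probability that some interval of length $\sigma$ in $I$ contains at least $m$ eigenvalues of $H_t+W$ is at most $E^{(C_1-B)(m-2)}$.
\item[(ii)] The probability that some interval of length $\sigma$ in $I$ has a spectral subspace of dimension at least two containing a visible vector is at most $E^{C_1-B}$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof, the exponents in $E^C$ do not depend on $N$ or $B$. We may assume that $t\in[0,2\pi]$. Let $\Pi$ be the spectral projection of $H_t$ onto $(-\infty,E^2]$. Weyl's law and $L^p$ elliptic estimates give
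\[
\dim\ran\Pi\le E^C,\qquad\|u\|_{C^1}\le E^C\|u\|\quad(u\in\ran\Pi).
\]
So we can choose at most $E^C$ points $x_p\in M\setminus T_{2r}$, independent of $t$, such that for $u\in\ran\Pi$,
\begin{equation}\label{sample}
\|u\|\le1,\quad\|u\|_{L^2(M\setminus T_{2r})}\ge\frac1{2E}
\quad\Longrightarrow\quad\max_p|u(x_p)|\ge\frac cE.
\end{equation}
Define $e_p\in\ran\Pi$ by $\langle u,e_p\rangle=u(x_p)$. Then $\|e_p\|\le E^C$.

\emph{Step 1: a rank-one model.}
Let $b_p\ge0$ be standard smooth bumps of integral one, supported within distance $E^{-B'}$ of $x_p$. Let $w_p$ be independent and uniformly distributed on $[0,\delta]$, where $\delta=\sigma E^B$. Put
\[
W=\sum_pw_pb_p,\qquad A(w)=H_t|_{\ran\Pi}+\sum_pw_pe_pe_p^*.
\]
We have $\|\Pi W\Pi-\sum_p w_pe_pe_p^*\|\le\delta E^{C-B'}$. First choose $B'$ so that this is at most $\sigma$ and $W$ vanishes on $T_r$. Then choose $N_1$ so large that
\[
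\|W\|_{C^N}\le E^{-N},\qquad\|W\|_\infty^2\le\sigma,\qquad
2\sigma E^2+\delta\sum_p\|e_p\|^2\le1.
\]

Let $u$ be a unit vector in the spectral subspace of $H_t+W$ for an interval of length $\sigma$ in $I$, with centre $\lambda$. Applying $1-\Pi$ and $\Pi$ to $(H_t+W-\lambda)u$ gives
\[
\|(1-\Pi)u\|\le\sigma+\|W\|_\infty,\qquad\|(A(w)-\lambda)\Pi u\|\le4\sigma.
\]
Thus $u$ lies within $CE^{-2}$ of the spectral subspace of $A(w)$ for the concentric interval $J$ of length $\sigma'=2\sigma E^2$. The latter subspace therefore has at least the same dimension as the former. If $u$ is visible, \eqref{sample} gives an index $p$ with
\begin{equation}\label{weight}
\langle\mathbf 1_J(A(w))e_p,e_p\rangle\ge c^2E^{-2}.
\end{equation}

\emph{Step 2: counting.}
Let $\Omega_m$ be the event that some interval $J$ of length $\sigma'$, with centre in $I$, contains at least $m$ eigenvalues of $A(w)$. Unit vectors of the corresponding spectral subspace satisfy $\|(H_t-\lambda)u\|\le1$. If $m\ge3$, then Lemma \ref{guided} and \eqref{scales} show that this subspace contains a visible vector. So \eqref{weight} holds for some $p$.

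Let $w^p$ be obtained from $w$ by replacing $w_p$ with an independent copy. Let $S_p$ be the $\sigma'$-neighbourhood of the spectrum of $A(w^p)$. It does not depend on $w_p$, and $|S_p|\le\sigma E^C$. By interlacing, $J$ contains at least $m-1$ eigenvalues of $A(w^p)$. In particular, $J\subset S_p$. Hence
\[
\mathbf 1_{\Omega_m}(w)\le CE^2\sum_p\mathbf 1_{\Omega_{m-1}}(w^p)\,
\langle\mathbf 1_{S_p}(A(w))e_p,e_p\rangle.
\]
Rank-one spectral averaging states that the integral of the last factor over $w_p\in\R$ is at most $|S_p|$. Consequently
\[
\mathbb P(\Omega_m)\le E^C\frac\sigma\delta\,\mathbb P(\Omega_{m-1})\le E^{C_1-B}\,\mathbb P(\Omega_{m-1}),
\]
which proves (i). In case (ii), Step 1 supplies \eqref{weight}, and the same calculation applies with $m=2$.
\end{proof}

\section{The high-energy case}\label{high}

We keep the notation of Section \ref{clusters}.

\begin{thm}\label{link}
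For every $N$ there is $N'$ such that the following holds for all large $E$. Let $U$ be a smooth real potential that vanishes on $T_r$ and satisfies $\|U\|_\infty\le1$. Then there is a smooth real $W$, vanishing on $T_r$, with $\|W\|_{C^N}\le E^{-N}$, that has this property. If $V$ is smooth and real,
\[
\|V-V_0-U-W\|_\infty\le E^{-N'}\qquad\text{and}\qquad\lambda_m(0)\in[E,E^{1+\e}],
\]
then bands $m$ and $m+1$ of $V$ lie in the same connected component of its Bloch curve.
\end{thm}

\begin{proof}
Put $I'=[E/2,2E^{1+\e}]$. By \eqref{lip}, eigenvalues in $I$ move with speed at most $E$ as $t$ varies in $\R$.

\emph{Step 1: bounded clusters.}
Apply Lemma \ref{random} to $V_0+U$, with $N+3$ in place of $N$ and with $B=C_1+1$. Write $\sigma_1=E^{-N_1}$ and $m_0=N_1+5$. Use (i) with $m=m_0+1$, and take a union bound over a net in $[0,2\pi]$ of spacing $\sigma_1E^{-2}$. This gives a realization $W_1$ with the following property, which is stated so that it survives any further perturbation of uniform norm at most $\sigma_1/16$.
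\begin{enumerate}
\item[(a)] For every real $t$, every interval of length $\sigma_1/4$ centred in $I'$ contains at most $m_0$ eigenvalues.
\end{enumerate}

\emph{Step 2: separation at many points.}
Let $\mathcal T$ be a net in $[0,2\pi]$ of spacing $\sigma_1E^{-3}$. Apply Lemma \ref{random} to $V_0+U+W_1$, with $N+N_1+3$ in place of $N$ and with $B=C_1+N_1+4$. Denote the resulting length by $\sigma_2$; we may take $\sigma_2\le\sigma_1$. A union bound gives a realization $W_2$ for which the event in (ii) occurs at no $t\in\mathcal T$. Put $W=W_1+W_2$ and $\rho=\sigma_2E^{-3}$. We claim that $V_0+U+W$ has the following property.
\begin{enumerate}
\item[(b)] For $t\in\mathcal T$ and $\mu\in I'$, there is $t'\in\{t,t+\rho\}$ such that the eigenvalues of $H_{t'}$ in $[\mu-1,\mu+1]$ are simple and at least $\rho/2$ apart.
\end{enumerate}

If two consecutive eigenvalues of $H_t$ in $[\mu-3,\mu+3]$ are less than $\sigma_2$ apart, the span of their eigenvectors contains no visible vector. There is at most one such pair. Indeed, two pairs would span a space of dimension at least three whose unit vectors have norm at most $2/E$ outside $T_{2r}$. This would contradict Lemma \ref{guided} and \eqref{scales}.

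If no pair in $[\mu-2,\mu+2]$ is closer than $\rho/2$, take $t'=t$. Otherwise take $t'=t+\rho$, and let $\mathcal E$ be the span of the exceptional pair. The other gaps remain at least $\sigma_2/2$. The pair is isolated by a distance $\sigma_2$. So its eigenvalues at $t'$ are those of the compression of $H_t+\rho\dot H_t$ to $\mathcal E$, up to an error $O(\rho^2E^2/\sigma_2)=O(\rho/E)$. By Lemma \ref{guided}, the two eigenvalues of the compression of $\dot H_t$ differ by at least $2$. The new gap is thus at least $2\rho-\rho/2-o(\rho)$, which proves (b).

\emph{Step 3: consecutive bands nearly touch.}
Choose $N'$ so large that $\eta=2E^{-N'}$ satisfies
\begin{equation}\label{eta}
(2\eta)^{1/3}<(\rho/4)^{m_0^2}.
\end{equation}
This is possible because $m_0$ is fixed and $\rho$ is a fixed power of $E$. Let $V$ and $m$ be as in the statement. From now on all eigenvalues refer to $V$. Property (a) still holds. Property (b) holds with separation $\rho/4$ on $[\mu-\frac12,\mu+\frac12]$.

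Apply Lemma \ref{beam} to $V_0$, with a sufficiently high order of accuracy. The potential $U+W$ is bounded and vanishes on $T_r$. By \eqref{scales}, $\|(U+W)\varphi_\kappa\|$ is smaller than every power of $1/E$. So $\mu(\kappa)$ lies within $\eta$ of the spectrum of $H_{t(\kappa)}$ whenever $\mu(\kappa)\in I'$. For each such $\kappa$, at least one of the inequalities
\[
\mu(\kappa)\le\lambda_m(t(\kappa))+\eta,\qquad
\mu(\kappa)\ge\lambda_{m+1}(t(\kappa))-\eta
\]
holds. By Weyl's law and \eqref{lip}, both bands lie in the interior of $I'$. The first inequality therefore holds when $\mu(\kappa)$ is the lower end of $I'$, and the second when it is the upper end. By connectedness, both hold for some $\kappa$. Hence there is $t_0\in[0,2\pi]$ with
\begin{equation}\label{touch}
\lambda_{m+1}(t_0)-\lambda_m(t_0)\le2\eta.
\end{equation}

\emph{Step 4: the resultant.}
By (a), there is a circle about $\lambda_m(t_0)$, with radius between $\sigma_1/32$ and $\sigma_1/16$, whose distance from the spectrum of $H_{t_0}$ is at least $c\sigma_1/m_0$. Put $r_0=\sigma_1E^{-2}$. For $\lambda$ on this circle and complex $t$ with $|t-t_0|<r_0$,
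\[
\|(H_t-H_{t_0})(H_{t_0}-\lambda)^{-1}\|\le Cr_0Em_0/\sigma_1<1.
\]
So the circle encloses a constant number of eigenvalues of $H_t$, at most $m_0$. At $t=t_0$ these include $\lambda_m$ and $\lambda_{m+1}$.

Suppose that the connected component $Y$ containing band $m$ does not contain band $m+1$. The enclosed eigenvalues in $Y_t$, and those outside $Y_t$, are the roots of two monic polynomials with holomorphic coefficients and no common root. Their resultant
\[
\mathcal R(t)=\prod_{\lambda\in Y_t,\ \lambda'\notin Y_t}(\lambda-\lambda'),
\]
where the product is over enclosed eigenvalues, is holomorphic and nowhere zero for $|t-t_0|<r_0$. Each factor has modulus at most $1$. Thus $-\log|\mathcal R|$ is a nonnegative harmonic function, and $|\mathcal R(t_0)|\le2\eta$ by \eqref{touch}. Harnack's inequality gives
\[
|\mathcal R(t)|\le(2\eta)^{1/3}\qquad(|t-t_0|\le r_0/2).
\]
On the other hand, (b) supplies a real $t'$ in this disc with $|\mathcal R(t')|\ge(\rho/4)^{m_0^2}$. This contradicts \eqref{eta}.
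\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Let $\mathcal S$ be the residual set of potentials satisfying the conclusions of Lemmas \ref{bertini} and \ref{nonflat}. By \eqref{good} and Baire's theorem, it suffices to show that, for each $j$, the potentials $V$ with $(g,V)\in\mathcal O_j$ are dense.

Fix $V_0\in\mathcal S$ and an integer $N\geq1$. Bands $1$ and $j$ of $V_0$ are nonconstant. So the hypotheses of Theorem \ref{window} hold for both bands, with fixed constants, for all $V$ uniformly close to $V_0$.

Choose $i_0$ with $(1+\e)^{i_0}\ge10n$, and put $E_i=\Lambda^{(1+\e)^i}$. Define $M_0=N$ and $M_{i+1}=1+\max(M_i,M_i')$, where $M_i'$ is the exponent that Theorem \ref{link} assigns to $M_i$. These numbers do not depend on $\Lambda$.

For large $\Lambda$, apply Theorem \ref{link} successively for $i=0,\dots,i_0-1$, with $E=E_i$, exponent $M_i$, and $U=W^{(0)}+\dots+W^{(i-1)}$. Call the resulting potential $W^{(i)}$. This is allowed because the tube radii $E_i^{-1/4+\e}$ decrease with $i$.

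Now choose $V\in\mathcal S$ so close to $V_0+\sum_iW^{(i)}$ that $\|V-V_0\|_{C^N}\le C/\Lambda$ and
\[
\Bigl\|V-V_0-\sum_{i'\le i}W^{(i')}\Bigr\|_\infty\le E_i^{-M_i'}\qquad(0\le i<i_0).
\]
By Theorem \ref{link}, all bands of $V$ with $\lambda_m(0)\in[\Lambda,\Lambda^{10n}]$ lie in one connected component of $\mathcal C$. By Theorem \ref{window}, this component also contains bands $1$ and $j$.

Since $V\in\mathcal S$, this component is a Riemann surface, and its points over $t=0$ are simple eigenvalues. The multiple eigenvalues therefore form a discrete subset of it. So we can join $(0,\lambda_1(0))$ to $(0,\lambda_j(0))$ by a path that avoids them, which means that $(g,V)\in\mathcal O_j$. As $N$ is arbitrary and $\Lambda$ can be taken arbitrarily large, density follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1} and Corollary \ref{smooth}]
The preceding proof shows that $(g,V)\in\mathcal I_\ell$ for generic smooth $V$ whenever $g$ has a stable closed geodesic with $\ell\cdot\gamma\ne0$. By Lemma \ref{geod}, $\mathcal I_\ell$ is therefore dense in $\mathcal G^\beta\times C^\infty(M;\R)$ and $C^\infty$-dense in $\mathcal U_\ell\times C^\infty(M;\R)$. It is a $G_\delta$ set in both topologies, and its elements have irreducible Bloch varieties. This proves the theorem, and the corollary with $\mathcal U=\mathcal U_\ell$.
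\end{proof}

\end{document}
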